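\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\ta}{\tilde a}
\newcommand{\ev}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}

\begin{document}
\title[Transience and Bose--Einstein Condensation]{Transience and Bose--Einstein Condensation for Interacting Lattice Bosons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Bose--Hubbard model on $\Z^d$ with arbitrary non-negative, summable, translation invariant hopping and arbitrary on-site repulsion, the hard core included. We show that it condenses at some positive temperature and density if and only if the random walk of the hopping is transient. Hence, the Hohenberg--Mermin--Wagner theorem is sharp for every such hopping. Moreover, as the repulsion tends to zero after the thermodynamic limit, the condensate density converges to that of the ideal gas. For the standard and the fractional Laplacian and any finite repulsion, we obtain Einstein's formula for the condensate fraction in the dilute limit. The proofs rest on an infrared bound which does not need reflection positivity.
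\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Bose--Einstein condensation was discovered in the ideal gas, where it follows from a computation. On a lattice the outcome has a probabilistic formulation: the critical density is finite exactly when the random walk generated by the kinetic energy is transient. Whether condensation survives a repulsive interaction in the thermodynamic limit is one of the classical problems of mathematical physics, see \cite{LSSY}.

One half of the dichotomy has long been known to be stable. The arguments of Hohenberg \cite{Hoh} and of Mermin and Wagner \cite{MW} exclude the breaking of a continuous symmetry at positive temperature whenever the walk is recurrent, see \cite{BPK,ISV}. For the other half, the decisive tool has been the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS} and its quantum version by Dyson, Lieb and Simon \cite{DLS}. It gives condensation of hard-core bosons at half filling \cite{DLS,KLS,ALSSY}, and it extends to certain long-range couplings \cite{FILS}.

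This tool relies on reflection positivity, which is restrictive in two ways. It holds only for special hoppings, and for bosons it needs particle-hole symmetry, which fails at finite repulsion and away from half filling. For classical spins there are ways around it, such as \cite{GS}. For bosons, we mention the solution of the model on the complete graph \cite{BD} and the renormalization program \cite{BFKT}. Recently, condensation was proven for ground states of the dilute hard-sphere gas in $\R^3$ \cite{OA1}, and spontaneous magnetization for the nearest neighbor quantum Heisenberg ferromagnet \cite{OA2}. These results concern specific kinetic energies in dimension at least three. To our knowledge, it has remained open whether transience alone makes an interacting lattice gas condense.

We answer this question affirmatively for on-site interactions, Theorem~\ref{thm:main}. No regularity, monotonicity or moment condition is imposed on the hopping, and the dimension is arbitrary. We also locate the transition. For weak repulsion the condensate density approaches that of the ideal gas at every temperature and density, Theorem~\ref{thm:weak}. For power law dispersions the analogous statement holds at fixed finite repulsion and low density, Theorem~\ref{thm:dilute}. In particular, the critical temperature is asymptotically that of the ideal gas. For comparison, an upper bound of this kind for the continuum gas was proven in \cite{SU}.

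The main step is an infrared bound whose constant is the inverse of the condensate fraction, Theorem~\ref{thm:IR}. To prove it, we take two independent copies of the gas and let particles change copy when they hop. In a suitable basis this perturbation is a magnetic field, so it cannot increase the partition function. The resulting bound does not give condensation by itself. It does forbid an interval of values of the order parameter, and continuity in the symmetry breaking field then keeps the order parameter above this interval.

Several ingredients are borrowed. Sums and differences of duplicated variables are a standard source of correlation inequalities \cite{Gin,EM}, and two copies of the dimer model were twisted by a matrix connection in \cite{Ken}. The diamagnetism of bosons is due to Simon \cite{Sim}. The passage from susceptibilities to occupation numbers is that of \cite{FB,DLS}. Continuity arguments with a forbidden interval are familiar from \cite{BFS,Sla}.

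\medskip

{\bf Organization of the article}. Section~\ref{sec:results} introduces the model and contains the four theorems. The inequality for two copies is proven in Section~\ref{sec:lemma}. In Section~\ref{sec:IR} it is turned into Theorem~\ref{thm:IR} and into a criterion for condensation. We check this criterion by free energy estimates, which gives Theorem~\ref{thm:main} in Section~\ref{sec:dichotomy} and Theorems~\ref{thm:weak} and~\ref{thm:dilute} in Section~\ref{sec:ideal}.

\section{Main results}\label{sec:results}

Let $d\ge1$. A {\em hopping} is an even function $J:\Z^d\to[0,\infty)$ with $J(0)=0$ and $\sum_xJ(x)=1$. Its {\em dispersion} is the continuous function
\[
\eps(k)=\sum_{x\in\Z^d}J(x)(1-\cos k\cdot x),\qquad k\in[-\pi,\pi]^d,
\]
which is positive almost everywhere. We write $dk$ for the normalized Lebesgue measure on $[-\pi,\pi]^d$ and set, for $\lambda>0$,
\[
G=\int\frac{dk}{\eps(k)},\qquad G(\lambda)=\int_{\{\eps\le\lambda\}}\frac{dk}{\eps(k)}.
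\]
The random walk with step distribution $J$ is transient if and only if $G<\infty$, see \cite{Spi}. In this case we call $J$ {\em transient}, and $G(\lambda)\to0$ as $\lambda\to0$. Otherwise we call $J$ {\em recurrent}.

On the torus $\Lambda=(\Z/L\Z)^d$ we let $J_L(x,y)=\sum_{z\in\Z^d}J(x-y+Lz)$ for $x\ne y$ and $J_L(x,x)=0$. The degree $j=\sum_yJ_L(x,y)\le1$ does not depend on $x$. The Laplacian
\[
\LL f(x)=\sum_{y\in\Lambda}J_L(x,y)(f(x)-f(y))
\]
has the eigenfunctions $e^{ik\cdot x}$ with eigenvalues $\eps(k)$, where $k$ runs through $\Lambda^*=(2\pi/L)\Lambda$.

Let $a_x,a_x^*$ be the annihilation and creation operators on the bosonic Fock space over $\ell^2(\Lambda)$, and let $n_x=a_x^*a_x$. For $0<U<\infty$, $\mu\in\R$ and $h>0$, the {\em Bose--Hubbard Hamiltonian} is
\[
H=\sum_{x}a_x^*(\LL a)_x+\frac U2\sum_xa_x^*a_x^*a_xa_x-\mu\sum_xn_x-h\sum_x(a_x+a_x^*).
\]
For $U=\infty$, the {\em hard-core gas}, all operators are compressed to the subspace where $n_x\le1$ for all $x$. The interaction term is then absent, $a_x^2=0$ and $[a_x,a_x^*]=1-2n_x$. This is the spin-$1/2$ quantum XY model in a magnetic field.

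The Gibbs state at temperature $T=1/\beta\in(0,\infty)$ is $\ev{A}=Z^{-1}\tr(Ae^{-\beta H})$ with $Z=\tr e^{-\beta H}$. We fix a {\em density} $\rho>0$, with $\rho<1$ if $U=\infty$, and always choose the unique $\mu=\mu(L,h)$ for which $\ev{n_x}=\rho$. The {\em order parameter} and the {\em condensate density} are
\[
m=m(L,h)=\ev{a_x},\qquad \rho_0(T,\rho,U)=\liminf_{h\searrow0}\,\liminf_{L\to\infty}\,m(L,h)^2 .
\]
Thus, condensation is understood in the sense of Bogoliubov's quasi-averages, cf.\ \cite{LSY}. Note that $|\Lambda|m^2$ is a lower bound for the number of particles with momentum zero. Our upper bounds on $\rho_0$ are proven for the upper limits, so the choice of lower limits plays no role below.

We begin with the characterization of condensation.

\begin{theorem}[Condensation and transience]\label{thm:main}
Let $J$ be a hopping and $0<U\le\infty$. There are $T>0$ and $\rho$ with $\rho_0(T,\rho,U)>0$ if and only if $J$ is transient. In this case, for every $\tau>0$,
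\[
\lim_{\rho\searrow0}\ \inf_{0<T\le\tau\rho}\frac{\rho_0(T,\rho,U)}{\rho}=1.
\]
\end{theorem}

\begin{remark}[Examples]
For $d\ge3$ the theorem applies to every hopping whose support generates $\Z^d$. It also covers barely transient hoppings such as $J(x)\asymp|x|^{-4}\log^s(1+|x|)$, $s>0$, on $\Z^2$, and lacunary ones such as the hopping on $\Z$ which is supported on $\{\pm2^n\mid n\ge0\}$ with $J(\pm2^n)\asymp2^{-n/2}$.
\end{remark}

The critical density of the ideal gas is
\[
\rho_c(T)=\int\frac{dk}{e^{\eps(k)/T}-1},
\]
and its condensate density is $(\rho-\rho_c(T))_+$. The second result says that this formula is stable under a weak repulsion.

\begin{theorem}[Weak repulsion]\label{thm:weak}
Let $J$ be transient. For all $T,\rho>0$,
\[
\lim_{U\searrow0}\rho_0(T,\rho,U)=(\rho-\rho_c(T))_+ .
\]
\end{theorem}

If the dispersion behaves like a power, we can keep $U$ fixed and let the density tend to zero instead. We define the critical temperature $T_0(\rho)$ of the ideal gas by $\rho_c(T_0(\rho))=\rho$.

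\begin{theorem}[Einstein's formula in the dilute limit]\label{thm:dilute}
Let $0<\alpha<d$. Assume that $\eps(k)>0$ for $k\ne0$ and that $\eps(k)/|k|^\alpha$ has a limit in $(0,\infty)$ as $k\to0$. Then, for all $0<U<\infty$ and $t>0$,
\[
\lim_{\rho\searrow0}\frac{\rho_0(t\,T_0(\rho),\rho,U)}{\rho}=\big(1-t^{d/\alpha}\big)_+ .
\]
\end{theorem}

This includes nearest neighbor hopping for $d\ge3$, where $\alpha=2$, and the fractional Laplacians of order $\alpha<\min\{2,d\}$.

To state the estimate behind these results, we need the {\em Duhamel inner product}
\[
(A,B)=\int_0^1(A,B)_s\,ds,\qquad (A,B)_s=\frac1Z\tr\big(A^*e^{-s\beta H}Be^{-(1-s)\beta H}\big).
\]
The centered operators, their Fourier transforms and the momentum distribution outside the condensate are
\[
\ta_x=a_x-m,\qquad A_k=|\Lambda|^{-1/2}\sum_xe^{-ik\cdot x}\ta_x,\qquad\gamma(k)=\ev{A_k^*A_k}.
\]
Throughout, we let $g=U$ if $U<\infty$ and $g=2$ if $U=\infty$.

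\begin{theorem}[Infrared bound]\label{thm:IR}
Let $J$ be any hopping and $0<U\le\infty$. For all $T$, $\rho$, $L$, $h$ and $k\in\Lambda^*$,
\begin{equation}\label{eq:IR1}
(A_k,A_k)\le\frac{\rho}{m^2}\cdot\frac{T}{\eps(k)+h/m}.
\end{equation}
If $U<\infty$ or $\rho\le1/2$, then also
\begin{equation}\label{eq:IR2}
\gamma(k)\le\frac{\rho}{m^2}\Big(\frac12+\frac{T+g\rho}{\eps(k)+h/m}\Big).
\end{equation}
\end{theorem}

For the ideal gas one has $(A_k,A_k)=T/(\eps(k)+h/m)$. So \eqref{eq:IR1} loses only the factor $\rho/m^2$, however strong the repulsion is.

\begin{remark}[Scope of the results]
Some restriction on $\rho$ or $U$ is needed for condensation, since strong repulsion at integer density produces a Mott insulator \cite{FFU}. Our proof uses in an essential way that the interaction is on-site, and it does not apply to the continuum gas. We also make no statement about the torus at $h=0$.
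\end{remark}

\section{The main technical lemma}\label{sec:lemma}

We first collect some standard facts. For $U=\infty$ the Hilbert space has finite dimension. For $U<\infty$ and $N=\sum_xn_x$, the interaction is at least $\frac U2(N^2/|\Lambda|-N)$, while the linear and quadratic terms are bounded relative to $N+1$. Hence, $H$ is self-adjoint on the domain of $N^2$, and the vectors with bounded particle number form a core. The function $Z$ is finite and smooth in the coefficients of the linear and quadratic terms, and its derivatives are given by Duhamel's formula. Let $H_M$ be the compression of $H$ to $\{N\le M\}$. Then $e^{-\beta H_M}\to e^{-\beta H}$ strongly, and the traces converge by the min-max principle. The same applies to the Hamiltonians for two copies below.

The function $\log Z$ is strictly convex in $\mu$. So $\mu(L,h)$ is well defined, and $\mu(L,h)$ and $m(L,h)$ are continuous in $h$. At fixed $\mu$, the function $\log Z$ is even and strictly convex in $h$, and $H$ is a real matrix in the occupation number basis. Together with the Cauchy--Schwarz inequality this gives
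\begin{equation}\label{eq:basic}
0<m\le\sqrt\rho,\qquad\ev{a_x^*a_y}\le\rho .
\end{equation}
The off-diagonal entries of $H$ in this basis are non-positive, so all entries of $e^{-\beta H}$ are non-negative.

For $u:\Lambda\to\R$ we write $\ta(u)=\sum_xu(x)\ta_x$. All our lower bounds on $\rho_0$ come from the following inequality.

\begin{lemma}[Main technical lemma]\label{lem:main}
Let $f:\Lambda\to\R$ and $u=(m\LL+h)f$. Then
\[
\beta\,(\ta(u),\ta(u))\le\frac12\sum_{x,y}J_L(x,y)(f(x)-f(y))^2\ev{a_x^*a_y}+hm\sum_xf(x)^2 .
\]
\end{lemma}

\begin{proof}
Denote the right hand side by $R$. We consider $\mathbf H=H\otimes1+1\otimes H$ and write $a_x$ and $a_x'$ for the operators of the first and the second copy.

\emph{Step 1: A change of basis.} Fix $\vartheta\in\{0,\pi/4\}$ and define
\[
b_x=\frac{e^{i\vartheta}a_x+e^{-i\vartheta}a_x'}{\sqrt2},\qquad c_x=\frac{e^{i\vartheta}a_x-e^{-i\vartheta}a_x'}{i\sqrt2}.
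\]
With $z=e^{-2i\vartheta}$, we have for all $x,y$
\begin{equation}\label{eq:bc}
\begin{aligned}
b_x^*b_y+c_x^*c_y&=a_x^*a_y+a_x'^*a_y',\\
b_x^*b_y-c_x^*c_y&=z\,a_x^*a_y'+\bar z\,a_x'^*a_y,\\
\sqrt2\,(\cos\vartheta\,b_x^*+\sin\vartheta\,c_x^*)&=a_x^*+a_x'^*,\\
\sqrt2\,(\cos\vartheta\,b_x^*-\sin\vartheta\,c_x^*)&=z\,a_x^*+\bar z\,a_x'^* .
\end{aligned}
\end{equation}
Therefore, $\mathbf H=\mathbf D-\mathbf K$, where
\begin{align*}
\mathbf K&=\sum_{x,y}J_L(x,y)(b_x^*b_y+c_x^*c_y)\\
&\qquad+\sqrt2\,h\sum_x\big(\cos\vartheta\,(b_x+b_x^*)+\sin\vartheta\,(c_x+c_x^*)\big)
\end{align*}
and $\mathbf D$ is the sum of $(j-\mu)\sum_x(n_x+n_x')$ and the two interaction terms. We claim that there is an orthonormal product basis in which all $n_x+n_x'$ are diagonal, all $b_x$ and $c_x$ have non-negative entries, and $\mathbf D$ has non-positive off-diagonal entries.

If $U<\infty$, the $b_x,c_x$ satisfy the canonical commutation relations, and we take their occupation number basis. Omitting the index $x$, we have $a=e^{-i\vartheta}(b+ic)/\sqrt2$ and $a'=e^{i\vartheta}(b-ic)/\sqrt2$. This gives
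\[
a^{*2}a^2+a'^{*2}a'^2=\tfrac12\big(b^{*2}b^2+c^{*2}c^2\big)+2\,b^*b\,c^*c-\tfrac12\big(b^{*2}c^2+c^{*2}b^2\big).
\]
The first two terms are diagonal and the last one has non-positive entries. Since $U>0$, the claim follows.

If $U=\infty$, the operators $b^*$ and $c^*$ at one site commute and satisfy $b^{*2}=c^{*2}=a^*a'^*$ and $b^*c^*=0$. Let $\Omega$ be the vacuum of this site. The vectors $\Omega$, $b^*\Omega$, $c^*\Omega$, $a^*a'^*\Omega$ form an orthonormal basis, and $b^*$ and $c^*$ map each of them to another one or to zero. The operator $n+n'$ is diagonal, and hence so is $\mathbf D$. This proves the claim.

\emph{Step 2: Diamagnetism.} For $t\in\R$, let $\mathbf K(t)$ be obtained from the formula for $\mathbf K$ by the substitution
\[
b_x\mapsto e^{-itf(x)}b_x,\qquad c_x\mapsto e^{itf(x)}c_x .
\]
We set $\mathbf H(t)=\mathbf D-\mathbf K(t)$, leaving $\mathbf D$ unchanged. Each summand of $\mathbf K$ has non-negative entries and is only multiplied by a phase. So, after compression to total particle number at most $M$ and for a large constant $C$, the entries of $C-\mathbf H(t)$ are bounded in modulus by the entries of $C-\mathbf H(0)$. Expanding the exponential and letting $M\to\infty$, we find
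\[
\tr e^{-\beta\mathbf H(t)}\le\tr e^{-\beta\mathbf H(0)} .
\]
Hence, the second derivative of the left hand side at $t=0$ is non-positive. With $Y=\mathbf K'(0)$ this reads $\beta^2(Y,Y)+\beta\ev{\mathbf K''(0)}\le0$, where both terms refer to $\mathbf H$. The first and third identity in \eqref{eq:bc} give $\ev{\mathbf K''(0)}=-4R$. Thus,
\begin{equation}\label{eq:Y}
\beta\,(Y,Y)\le4R .
\end{equation}

\emph{Step 3: Projection onto one copy.} The second and fourth identity in \eqref{eq:bc} give
\begin{align*}
Y&=i\sum_{x,y}J_L(x,y)(f(x)-f(y))\big(z\,a_x^*a_y'+\bar z\,a_x'^*a_y\big)\\
&\qquad+ih\sum_xf(x)\big(z\,a_x^*+\bar z\,a_x'^*-\bar z\,a_x-z\,a_x'\big).
\end{align*}
We insert $a_x=m+\ta_x$ and $a_x'=m+\ta_x'$. The constant terms cancel, and we obtain $Y=Y_1+Y_2+Y_{12}$ with
\[
Y_1=iz\,\ta(u)^*-i\bar z\,\ta(u),\qquad Y_2=i\bar z\,\ta'(u)^*-iz\,\ta'(u).
\]
Here $Y_{12}$ is a sum of products of a centered operator of the first copy and a centered operator of the second copy. We have
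\[
(A\otimes A',B\otimes B')_s=(A,B)_s(A',B')_s\qquad\text{and}\qquad(1,B)_s=\ev B .
\]
So $Y_1$, $Y_2$ and $Y_{12}$ are mutually orthogonal, and $(Y_1,Y_1)+(Y_2,Y_2)\le(Y,Y)$.

Let $P=i(\ta(u)^*-\ta(u))$ and $Q=\ta(u)^*+\ta(u)$. For $\vartheta=0$ we have $Y_1=P$ and $Y_2=P'$. For $\vartheta=\pi/4$ we have $z=-i$, so $Y_1=Q$ and $Y_2=-Q'$. Now \eqref{eq:Y} yields $\beta(P,P)\le2R$ and $\beta(Q,Q)\le2R$. Finally, $(A^*,A^*)=(A,A)$ and the parallelogram law show that $(P,P)+(Q,Q)=4(\ta(u),\ta(u))$.
\end{proof}

\section{Infrared bound and a criterion for condensation}\label{sec:IR}

For a function $v$ on $\Lambda^*$ we write $\Av v=|\Lambda|^{-1}\sum_kv(k)$. If $v$ is continuous and periodic, then $\Av v\to\int v\,dk$ as $L\to\infty$. By Parseval's identity,
\[
\Av\gamma=\rho-m^2 .
\]
We denote the density of particles with kinetic energy above $\lambda>0$ by
\[
\rho_{>\lambda}=\Av\big(1_{\{\eps>\lambda\}}\gamma\big).
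\]
The next proposition reduces condensation to an upper bound on this quantity.

\begin{proposition}[Criterion for condensation]\label{prop:crit}
Let $J$ be transient, and let $U<\infty$ or $\rho\le1/2$. Let $\lambda,q>0$ be such that, for all sufficiently large $L$,
\begin{itemize}
\item[(i)] $\rho_{>\lambda}\le\rho-q$ for all $h>0$,
\item[(ii)] $\liminf_{h\to\infty}m(L,h)^2\ge q$.
\end{itemize}
Then
\[
\rho_0\ge q-2\sqrt{\rho\,(\lambda+T+g\rho)\,G(\lambda)} .
\]
\end{proposition}

We first deduce the proposition from Theorem~\ref{thm:IR} and prove the theorem afterwards.

\begin{proof}
Let $\Delta=\rho(\lambda+T+g\rho)G(\lambda)$. We may assume $\Delta<q^2/4$. Fix $\Delta'\in(\Delta,q^2/4)$ and $h_0>0$. By (i), \eqref{eq:IR2} and \eqref{eq:basic}, we have for large $L$ and all $h\ge h_0$
\[
m^2(q-m^2)\le m^2\Av\big(1_{\{\eps\le\lambda\}}\gamma\big)\le\rho\Av\Big[1_{\{\eps\le\lambda\}}\Big(\frac12+\frac{T+g\rho}{\eps+h_0/\sqrt\rho}\Big)\Big].
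\]
The function in square brackets is bounded, upper semicontinuous and independent of $h$ and $L$. Its integral is at most $(\lambda+T+g\rho)G(\lambda)$. So there is $L_0$ such that
\[
m^2(q-m^2)\le\Delta'\qquad\text{for all }L\ge L_0,\ h\ge h_0 .
\]
For such $L$, the continuous function $h\mapsto m^2$ on $[h_0,\infty)$ avoids the non-empty open interval with endpoints $q/2\pm\sqrt{q^2/4-\Delta'}$. By (ii) it lies above this interval for large $h$, and therefore for all $h\ge h_0$. In particular,
\[
m(L,h_0)^2\ge\frac q2+\sqrt{\frac{q^2}4-\Delta'}\ge q-2\sqrt{\Delta'} .
\]
We now let $L\to\infty$, $\Delta'\searrow\Delta$ and $h_0\searrow0$.
\end{proof}

For an operator $A$ we set $\mathcal C(A)=\ev{[A^*,[H,A]]}$. We recall the Falk--Bruch inequality, in a weak form, and the Bogoliubov inequality, cf.\ \cite{FB,DLS}.

\begin{lemma}\label{lem:FB}
For polynomials $A,B$ in the operators $a_x,a_x^*$, we have
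\begin{itemize}
\item[(a)] $(A,A)\le\frac12\ev{A^*A+AA^*}\le(A,A)+\frac12\sqrt{\beta\,(A,A)\,\mathcal C(A)}$,
\item[(b)] $|\ev{[B,A]}|^2\le\beta\,(A,A)\,\mathcal C(B)$.
\end{itemize}
\end{lemma}

\begin{proof}
Take an eigenbasis of $H$ with Gibbs weights $p_r$. Let $\ell_{rs}$ be the logarithmic mean of $p_r$ and $p_s$, which lies between their minimum and their arithmetic mean. The quantities $(A,A)$, $\frac12\ev{A^*A+AA^*}$ and $\beta\,\mathcal C(A)$ are the sums of $|A_{rs}|^2$ against the weights
\[
\ell_{rs},\qquad\frac{p_r+p_s}2,\qquad\frac{(p_r-p_s)^2}{\ell_{rs}},
\]
respectively. So (a) follows from $\ell_{rs}\le\frac12(p_r+p_s)\le\ell_{rs}+\frac12|p_r-p_s|$ and the Cauchy--Schwarz inequality. For (b), apply the latter to $\ev{[B,A]}=\sum_{r,s}B_{rs}A_{sr}(p_r-p_s)$.
\end{proof}

\begin{lemma}\label{lem:comm}
If $U<\infty$ or $\rho\le1/2$, then $\mathcal C(A_k)\le\eps(k)+h/m+2g\rho$.
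\end{lemma}

\begin{proof}
Let $\Phi_x=h+\sum_yJ_L(x,y)a_y$. We have
\[
[a_x,H]=(\LL a)_x-\mu a_x-h+W_x,
\]
where $W_x=Ua_x^*a_xa_x$ if $U<\infty$ and $W_x=2n_x\Phi_x$ if $U=\infty$. The left hand side and $(\LL a)_x$ have expectation zero. Moreover, $\ev{W_x}\ge0$, because $W_x$ and $e^{-\beta H}$ have non-negative entries. Hence,
\begin{equation}\label{eq:mu}
-\mu\le h/m .
\end{equation}
Furthermore, $\mathcal C(A_k)=\sum_ye^{ik\cdot(y-x)}\ev{[[a_x,H],a_y^*]}$ for any $x$. If $U<\infty$, this equals $\eps(k)-\mu+2U\rho$, and \eqref{eq:mu} gives the statement.

If $U=\infty$, we write $[a_x,H]=(j-\mu)a_x-(1-2n_x)\Phi_x$ and find, for $y\neq x$,
\begin{align*}
[[a_x,H],a_x^*]&=(j-\mu)(1-2n_x)+2a_x^*\Phi_x,\\
[[a_x,H],a_y^*]&=-J_L(x,y)\big(1-2(n_x-n_y)^2\big).
\end{align*}
We have $\ev{a_x^*\Phi_x}\le hm+j\rho$ by \eqref{eq:basic}, and $\ev{(n_x-n_y)^2}\le2\rho$. Therefore,
\[
\mathcal C(A_k)\le\eps(k)-\mu(1-2\rho)+2hm+4\rho .
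\]
By \eqref{eq:mu}, $\rho\le1/2$ and $m^2\le\rho$, the two middle terms add up to at most $h/m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:IR}]
We apply Lemma~\ref{lem:main} to $f(x)=\cos k\cdot x$ and to $f(x)=\sin k\cdot x$. In both cases $u=(m\eps(k)+h)f$. The matrix $(\ta_x,\ta_y)$ is real and symmetric. So, adding the two inequalities, dividing by $|\Lambda|$ and using \eqref{eq:basic}, we get
\[
\beta\,(m\eps(k)+h)^2(A_k,A_k)\le\rho\,\eps(k)+hm\le\frac\rho m\,(m\eps(k)+h).
\]
This is \eqref{eq:IR1}.

For \eqref{eq:IR2}, let $E=\eps(k)+h/m$ and $r=\rho/m^2\ge1$. The expectation of $[A_k,A_k^*]$ is $1$ if $U<\infty$ and $1-2\rho\ge0$ if $U=\infty$. Hence, $\gamma(k)\le\frac12\ev{A_k^*A_k+A_kA_k^*}$. Lemma~\ref{lem:FB}~(a), Lemma~\ref{lem:comm} and \eqref{eq:IR1} now give
\[
\gamma(k)\le\frac{rT}E+\frac12\sqrt{r\Big(1+\frac{2g\rho}E\Big)}\le\frac{rT}E+\frac r2\Big(1+\frac{2g\rho}E\Big),
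\]
since the number under the root is at least one.
\end{proof}

\section{Transient and recurrent hopping}\label{sec:dichotomy}

The assumptions of Proposition~\ref{prop:crit} can be read off from the free energy. Let $S$ be the von Neumann entropy of the Gibbs state. As $\eps(0)=0$, the kinetic energy per site is $\Av(\eps\gamma)$. We set
\[
F=\Av(\eps\gamma)-\frac{TS}{|\Lambda|},\qquad\phi(E)=T\log\big(1-e^{-\beta E}\big),\qquad\nu(E)=\frac1{e^{\beta E}-1}
\]
for $E>0$. The function $\phi$ is concave with $\phi'=\nu$, and $-\phi(E)\le T\nu(E)\le T^2/E$.

\begin{lemma}\label{lem:free}
The following holds for all $L$ and $h>0$.
\begin{itemize}
\item[(a)] For every $E:\Lambda^*\to(0,\infty)$,
\[
\Av\big((\eps-E)\gamma\big)\le F-\Av\phi(E).
\]
\item[(b)] If $\rho<1$ and $m_*=\sqrt{\rho(1-\rho)}$, then
\[
F\le\rho^2+2h(m-m_*).
\]
\item[(c)] Let $U<\infty$ and $\eta>0$. If $\rho_{\eta,L}:=\Av\nu(\eps+\eta)<\rho$ and $m_*=\sqrt{\rho-\rho_{\eta,L}}$, then
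\[
F\le\Av\phi(\eps+\eta)-\eta\rho_{\eta,L}+U\rho^2+2h(m-m_*).
\]
\end{itemize}
In both (b) and (c), we have $\liminf_{h\to\infty}m\ge m_*$.
\end{lemma}

\begin{proof}
(a) We regard the Gibbs state as a state on the full Fock space. For $U=\infty$ this does not change $S$, $\ev{a_x}$ or $\ev{a_x^*a_y}$. On Fock space, $\sum_kE(k)A_k^*A_k$ is unitarily equivalent to a free Hamiltonian by a Weyl shift, so its free energy is $\sum_k\phi(E(k))$. The Gibbs variational principle gives $\sum_kE(k)\gamma(k)-TS\ge\sum_k\phi(E(k))$, which is (a).

For (b) and (c), we use that the Gibbs state minimizes $\ev H-TS$ and compare it with trial states of density $\rho$. The terms containing $\mu$ cancel. The interaction energy of the Gibbs state is non-negative and is dropped.

(b) Take the product of the vectors $\sqrt{1-\rho}\,|0\rangle+\sqrt\rho\,|1\rangle$. Its entropy and interaction energy vanish, its order parameter is $m_*$, and its kinetic energy per site is $j(\rho-m_*^2)\le\rho^2$.

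(c) Take the Gibbs state of the ideal gas with dispersion $\eps+\eta$ and shift all $a_x$ by $m_*$. Its kinetic energy minus $T$ times its entropy equals $\Av\phi(\eps+\eta)-\eta\rho_{\eta,L}$ per site. By Wick's rule, its interaction energy per site is
\[
\frac U2\big(m_*^4+4m_*^2\rho_{\eta,L}+2\rho_{\eta,L}^2\big)\le U\rho^2 .
\]

Finally, (a) with $E=\eps+1$ gives $F\ge\phi(1)-\rho$. Dividing (b) or (c) by $h$ and letting $h\to\infty$ proves the last statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $J$ be transient. Fix $\tau>0$ and $\delta\in(0,1/2)$, and let $K=(3+4G\tau^2)/\delta$. For $\rho\le\delta$ and $T\le\tau\rho$, we check the assumptions of Proposition~\ref{prop:crit} with
\[
\lambda=K\rho,\qquad q=(1-\delta)\rho .
\]
Let $m_*$ be as in Lemma~\ref{lem:free}~(b). Then $m_*^2\ge q$, so (ii) holds. If $m\ge m_*$, then $\rho_{>\lambda}\le\rho-m^2\le\rho-q$. If $m<m_*$, then $F\le\rho^2$, and Lemma~\ref{lem:free}~(a) with $E=(\eps+\rho)/2$ gives
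\[
\frac12\Av(\eps\gamma)\le\frac32\rho^2+2T^2\Av\frac1{\eps+\rho}.
\]
The last average does not depend on $h$ and is at most $G$ for large $L$. Hence,
\[
\rho_{>\lambda}\le\frac{\Av(\eps\gamma)}\lambda\le\frac{3\rho^2+4GT^2}{K\rho}\le\delta\rho=\rho-q .
\]
So (i) holds as well, and the proposition yields
\[
1\ge\frac{\rho_0}\rho\ge1-\delta-2\sqrt{(K+\tau+g)\,G(K\rho)} .
\]
We let $\rho\searrow0$ and then $\delta\searrow0$.

Now let $J$ be recurrent. We include the classical argument of \cite{Hoh,MW} for completeness. For $B=|\Lambda|^{-1/2}\sum_xe^{ik\cdot x}n_x$, we have $\ev{[B,A_k]}=-m$ and
\[
\mathcal C(B)=\frac1{|\Lambda|}\sum_{x,y}J_L(x,y)\,|e^{ik\cdot x}-e^{ik\cdot y}|^2\ev{a_x^*a_y}+2hm\le2\big(\rho\,\eps(k)+h\sqrt\rho\big).
\]
Lemma~\ref{lem:FB} gives $(A_k,A_k)\le\gamma(k)+\frac12$ and then $m^2\le\beta(2\gamma(k)+1)(\rho\,\eps(k)+h\sqrt\rho)$. We divide by the last factor and average over $k$ to obtain
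\[
\limsup_{L\to\infty}m^2\le\beta\,(2\rho+1)\Big(\int\frac{dk}{\rho\,\eps(k)+h\sqrt\rho}\Big)^{-1}.
\]
Since $G=\infty$, the right hand side tends to zero as $h\searrow0$.
\end{proof}

\section{Comparison with the ideal gas}\label{sec:ideal}

The thermal trial state gives two-sided bounds on $\rho_0$, from which both remaining theorems follow. For $\eta>0$ let $\rho_\eta=\int\nu(\eps+\eta)\,dk$. If $J$ is transient, this is a continuous function of $\eta$ which decreases strictly from $\rho_c(T)$ to $0$.

\begin{proposition}\label{prop:two}
Let $J$ be transient and $U<\infty$.
\begin{itemize}
\item[(a)] For all $\lambda>0$ and $\delta\in(0,1)$,
\[
\rho_0\ge\rho-\rho_c\Big(\frac T{1-\delta}\Big)-\frac{2U\rho^2}{\delta\lambda}-2\sqrt{\rho\,(\lambda+T+U\rho)\,G(\lambda)} .
\]
\item[(b)] For all $\eta>0$ with $\rho_\eta<\rho$,
\[
\rho_0\le\rho-\rho_\eta+\frac{U\rho^2}\eta .
\]
\end{itemize}
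\end{proposition}

\begin{proof}
(a) Let $q$ be the sum of the first three terms on the right hand side. We may assume $q>0$. Put $\eta=U\rho$. Since $\rho_\eta<\rho_c(T)<\rho-q$, Lemma~\ref{lem:free}~(c) applies for large $L$, with $m_*^2\ge q$. This gives assumption (ii) of Proposition~\ref{prop:crit}, and it gives (i) whenever $m\ge m_*$.

For $m<m_*$ we use Lemma~\ref{lem:free}~(a) with
\[
E=\eps+\eta-\delta\lambda1_{\{\eps>\lambda\}}\ge(1-\delta)\eps+\eta .
\]
Together with Lemma~\ref{lem:free}~(c) and the concavity of $\phi$, this yields
\begin{align*}
\delta\lambda\,\rho_{>\lambda}&\le\eta\rho+U\rho^2+\Av\big(\phi(\eps+\eta)-\phi(E)\big)\\
&\le2U\rho^2+\delta\lambda\Av\nu\big((1-\delta)\eps+\eta\big).
\end{align*}
The last average does not depend on $h$, and its limit as $L\to\infty$ is strictly smaller than $\rho_c(T/(1-\delta))$. So (i) holds for large $L$, and Proposition~\ref{prop:crit} gives the statement.

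(b) Lemma~\ref{lem:free}~(a) with $E=\eps+\eta$ and Lemma~\ref{lem:free}~(c) give, for large $L$,
\[
-\eta(\rho-m^2)\le-\eta\rho_{\eta,L}+U\rho^2+2h\sqrt\rho .
\]
We let $L\to\infty$ and then $h\searrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
In Proposition~\ref{prop:two}~(a) we let $U$, then $\lambda$, and then $\delta$ tend to zero. By dominated convergence, $\rho_c$ is continuous. Hence, $\liminf_{U\searrow0}\rho_0\ge(\rho-\rho_c(T))_+$.

Conversely, Proposition~\ref{prop:two}~(b) gives $\limsup_{U\searrow0}\rho_0\le\rho-\rho_\eta$ whenever $\rho_\eta<\rho$. The supremum of these $\rho_\eta$ is $\min\{\rho,\rho_c(T)\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dilute}]
Let $\kappa$ be the limit of $\eps(k)/|k|^\alpha$. The assumptions imply that $\eps(k)/|k|^\alpha$ is bounded below by a positive constant. So $J$ is transient and $G(\lambda)=O(\lambda^{d/\alpha-1})$. Substituting $k=T^{1/\alpha}p$ and using dominated convergence, we find for each $s\ge0$, as $T\to0$,
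\[
T^{-d/\alpha}\int\frac{dk}{e^{\eps(k)/T+s}-1}\longrightarrow I(s):=\frac1{(2\pi)^d}\int_{\R^d}\frac{dp}{e^{\kappa|p|^\alpha+s}-1}.
\]
The function $I$ is finite and continuous on $[0,\infty)$ and decreases strictly to $0$. From now on, let $T=t\,T_0(\rho)$ and $\rho\to0$. Then $T\to0$ and $\rho\sim I(0)(T/t)^{d/\alpha}$. In particular, $\rho=o(T)$.

We apply Proposition~\ref{prop:two}~(a) with fixed $\delta$ and $\lambda=\sqrt{\rho T}$, so that $\rho=o(\lambda)$ and $\lambda=o(T)$. Then $2U\rho^2/(\delta\lambda)=o(\rho)$ and
\[
(\lambda+T+U\rho)\,G(\lambda)=O\big(T\lambda^{d/\alpha-1}\big)=o\big(T^{d/\alpha}\big)=o(\rho).
\]
Therefore, $\liminf\rho_0/\rho\ge1-(t/(1-\delta))^{d/\alpha}$. Letting $\delta\searrow0$ and recalling $\rho_0\ge0$ gives the lower bound.

For the upper bound, choose $s>0$ with $t^{d/\alpha}I(s)/I(0)<1$ and apply Proposition~\ref{prop:two}~(b) with $\eta=sT$. As $U\rho^2/\eta=o(\rho)$, we get
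\[
\limsup_{\rho\searrow0}\frac{\rho_0}\rho\le1-t^{d/\alpha}\frac{I(s)}{I(0)} .
\]
The infimum over these $s$ is $(1-t^{d/\alpha})_+$.
\end{proof}

\end{document}
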